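\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{A backward semigroup approach to Markov equilibria for discounted stochastic games with a continuum of states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle two existence questions for discounted stochastic games with finite action sets, a Borel state space and absolutely continuous transitions. If the players receive private payoff shocks of logit type, as in dynamic discrete choice games, then a pure stationary Markov perfect equilibrium always exists. Without shocks, or with uniform shocks, there is a game with two players, two actions each and positive analytic transition densities which has no Nash equilibrium in Markov strategies, even time-dependent ones. The second result strengthens the counterexample of Levy and McLennan \cite{LM}. The first rests on the fact, proved here, that every finite game has only finitely many logit equilibria.
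\end{abstract}

\section{Introduction}

Discounted stochastic games go back to Shapley \cite{S}, and Fink \cite{F} showed that they have stationary equilibria when states and actions are finite. For a general state space, Mertens and Parthasarathy \cite{MP} obtained equilibria which depend on the history. Most later work assumes that all transitions are absolutely continuous with respect to one measure. Under this assumption there are stationary $\varepsilon$-equilibria (Nowak \cite{N}) and stationary equilibria with public randomization (Nowak and Raghavan \cite{NR}). Exact stationary equilibria are known under further structure, such as weak interaction (Horst \cite{H}), a publicly observed noise component (Duggan \cite{D}) or a decomposable coarser transition kernel (He and Sun \cite{HS}).

In the negative direction, Levy \cite{L} gave a game without Markov equilibria, but its transitions are deterministic. For absolutely continuous transitions, Levy and McLennan \cite{LM} gave a game with more than two players and no \emph{stationary} equilibrium. Markov and semi-Markov equilibria were studied by Chakrabarti \cite{C}. Barelli and Duggan \cite{BD} pointed out an error there and proved existence, in the atomless case, for strategies which recall the previous state and actions. Ja\'skiewicz and Nowak \cite{JN} showed that with finite action sets it is enough to recall the previous state. To our knowledge, it has remained open whether the date and the current state are enough, and whether two-player games always have stationary equilibria.

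A second question comes from empirical industrial organization. The standard model there gives each player private payoff shocks, usually of logit type. With finitely many states, a stationary equilibrium exists by Brouwer's theorem (see Aguirregabiria and Mira \cite{AM}). Estimation methods which allow continuous states, such as that of Bajari, Benkard and Levin \cite{BBL}, take its existence as a hypothesis. Private shocks provide no public randomization, so \cite{NR,D} do not apply, and we know of no general existence theorem for this model.

We answer both questions. Firstly, with shocks of logit type, a pure stationary Markov perfect equilibrium exists for any number of players, any discount factor and merely measurable data. Secondly, without shocks, a two-player game with analytic data may have no Markov equilibrium at all. The same happens with uniform shocks, so private information alone does not restore existence. Finally, in the example without shocks, a punishment which uses one bit of memory yields a pure subgame perfect equilibrium.

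Our scheme resembles that of Lin \cite{Lin}, who extended the work of Buckdahn, Cardaliaguet and Rainer \cite{BCR} on stochastic differential games. There, equilibrium is expressed by inequalities along the trajectory, which are handled with a backward semigroup. They are necessary by strict comparison and are enforced by punishments. They are then satisfied by solving a one-step problem locally and pasting the solutions along a partition of the state space. In discrete time our characterization is a form of the classical one-shot deviation principle. The pasting in \cite{Lin} gives approximate equilibria. We obtain exact ones from a pasting which depends continuously on the continuation payoff, by means of Fryszkowski's selection theorem \cite{Fr}. This requires one-step equilibria which survive every small perturbation, and we get them from a transcendence theorem of Ax \cite{Ax}.

For the counterexample we borrow from \cite{L,LM} the idea of placing the convexified solution outside a nonconvex set of one-step equilibrium payoffs. The new ingredient, which excludes time-dependent strategies, is a kernel that creates an additional symmetry at each backward step. The effect is reminiscent of Tsirelson's equation in discrete time \cite{Y}.

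Section 2 recalls the results from the literature that we use. Section 3 contains the characterization theorem, the existence theorem and the nonexistence theorem, together with their proofs.

\section{Preliminaries}

A set-valued map $F$ between metric spaces is \emph{lower semicontinuous} if $\mathrm{dist}(y,F(x_k))\to0$ whenever $x_k\to x$ and $y\in F(x)$. The first lemma is a special case of Castaing's representation \cite[Chapter III]{CV}.

\begin{lemma}\label{castaing}
Let $F$ be a lower semicontinuous map from a Euclidean space to the nonempty closed subsets of $\R^d$. Then there are Borel maps $\xi_l$, $l\geq1$, such that $F(x)$ is the closure of $\{\xi_l(x):l\geq1\}$ for every $x$.
\end{lemma}

A subset of $L^1(\lambda;\R^d)$ is \emph{decomposable} if, together with $z$ and $z'$, it contains $z1_E+z'1_{E^c}$ for every measurable set $E$. The following theorem is due to Fryszkowski \cite{Fr}. For this form see Bressan and Colombo \cite{BC}.

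\begin{lemma}\label{selection}
Let $X$ be a compact metric space and $\lambda$ a finite atomless measure. Every lower semicontinuous map from $X$ to the nonempty closed decomposable subsets of $L^1(\lambda;\R^d)$ has a continuous selection.
\end{lemma}

We also need two facts on analytic functions. The first follows from the curve selection lemma for semianalytic sets \cite{Lo}. The second is the one-variable case of Ax's theorem \cite[Theorem 3]{Ax}.

\begin{lemma}\label{curve}
If the zero set of a real-analytic map $\R^d\to\R^d$ has an accumulation point, then it contains the image of a nonconstant real-analytic map defined on an open interval.
\end{lemma}

\begin{lemma}\label{ax}
Let $y_1,\dots,y_r$, $r\geq1$, be real-analytic functions on an open interval, no nontrivial rational linear combination of which is constant. Then $\mathbb{C}(y_1,\dots,y_r,e^{y_1},\dots,e^{y_r})$ has transcendence degree at least $r+1$ over $\mathbb{C}$.
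\end{lemma}

We write $\lambda(v)=\int v\,d\lambda$ and $\osc v=\sup v-\inf v$, and we put $\sgn0=0$.

\section{Markov equilibria for discounted stochastic games}

The main results of this section are Theorem \ref{exist} (existence) and Theorem \ref{nonexist} (nonexistence). Both rely on the characterization in Theorem \ref{char}.

There are $N$ players. Player $i$ has a finite ordered action set $A_i$, and $A=\prod_iA_i$. The state space $S$ is standard Borel, and $\delta\in(0,1)$ is the discount factor. At date $n\geq0$ all players observe the state $s_n$, and player $i$ privately observes a shock $\varepsilon^i_n\in\R^{A_i}$ with law $\nu_i$. The shocks of date $n$ are independent of each other, of $s_n$ and of the past. The players then choose their actions simultaneously. The profile $a_n\in A$ is made public, and player $i$ receives
\[
r^i_n=u_i(s_n,a_n)+\varepsilon^i_n(a^i_n).
\]
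The next state is drawn from $q(\cdot|s_n,a_n)$. Throughout, we assume:

\medskip
$(H1)$ The functions $u_i$ are Borel, and for some constant $C$ we have $|u_i|\leq C$ and $\int|e|_\infty\,\nu_i(de)\leq C$.

$(H2)$ There are a probability measure $\lambda$ on $S$ and a Borel function $p$ such that $q(ds'|s,a)=p(s,a,s')\lambda(ds')$.
\medskip

The classical model is the case where each $\nu_i$ is the Dirac mass at $0$. A strategy of player $i$ chooses a mixed action as a Borel function of everything that the player has observed. The payoff is $\E\sum_{n\geq0}\delta^nr^i_n$.

\begin{definition}
A strategy of player $i$ is Markov if its mixed action at date $n$ depends only on $(n,s_n,\varepsilon^i_n)$, and stationary if it depends only on $(s_n,\varepsilon^i_n)$. A Markov perfect equilibrium is a profile of Markov strategies which is a Nash equilibrium, against all deviations, of the game started at any date and in any state.
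\end{definition}

For a Markov profile $\sigma$ and a bounded Borel function $v$, we define the backward semigroup
\[
G^{i}_{n,k}[v](s)=\E^\sigma\Big[\sum_{l=n}^{k-1}\delta^{l-n}r^i_l+\delta^{k-n}v(s_k)\ \Big|\ s_n=s\Big],\qquad n\leq k.
\]
It satisfies $G^i_{n,k}=G^i_{n,l}\circ G^i_{l,k}$ for $n\leq l\leq k$, and the comparison identity
\begin{equation}\label{comp}
G^i_{n,k}[v](s)-G^i_{n,k}[v'](s)=\delta^{k-n}\E^\sigma[(v-v')(s_k)\,|\,s_n=s].
\end{equation}
The continuation payoffs $V^i_n=\lim_kG^i_{n,k}[0]$ are bounded by $R=2C/(1-\delta)$. By (\ref{comp}), they form the only uniformly bounded solution of $V^i_n=G^i_{n,n+1}[V^i_{n+1}]$, $n\geq0$.

For $V\in L^\infty(\lambda;\R^N)$, the one-step game $g(s,V)\in(\R^A)^N$ is
\[
g_i(s,V)(a)=u_i(s,a)+\delta\int V^i(s')p(s,a,s')\lambda(ds').
\]
We extend payoffs multilinearly to mixed actions, and we put
\[
h_i(z)=\int\max_{a\in A_i}\big(z(a)+e(a)\big)\,\nu_i(de),\qquad z\in\R^{A_i}.
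\]
The function $h_i$ is $1$-Lipschitz for the supremum norm, and $|h_i(z)|\leq|z|_\infty+C$. Let $x^j_n(s)$ be the law of $a^j_n$ given $s_n=s$ under $\sigma$, and set
\[
z^i_n(s)=g_i(s,V_{n+1})\big(\cdot,x^{-i}_n(s)\big)\in\R^{A_i},\qquad W^i_n(s)=h_i(z^i_n(s)).
\]
Thus $W^i_n$ is the most that player $i$ can obtain by deviating at date $n$ only. The condition of interest is
\begin{equation}\label{dom}
V^i_n(s)=W^i_n(s),\qquad i=1,\dots,N.
\end{equation}

\begin{theorem}\label{char}
Let $\sigma$ be a Markov profile.

(i) If (\ref{dom}) holds for all $n$ and $s$, then $\sigma$ is a Markov perfect equilibrium.

(ii) Suppose that $p\geq c$ for a constant $c>0$, and that $\sigma$ is a Nash equilibrium for some initial state. Then (\ref{dom}) holds $\lambda$-a.e. for every $n\geq1$.
\end{theorem}

\begin{proof}
Let $\mathcal{F}_n$ be generated by $s_0,\dots,s_n$ and by all actions and shocks before date $n$. Let player $i$ use any strategy while the others follow $\sigma$. Given $\mathcal{F}_n$, the actions of the others have the product law $x^{-i}_n(s_n)$ and are independent of $(a^i_n,\varepsilon^i_n)$. Hence
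\begin{equation}\label{one}
\E[r^i_n+\delta V^i_{n+1}(s_{n+1})|\mathcal{F}_n]
=\E[z^i_n(s_n)(a^i_n)+\varepsilon^i_n(a^i_n)|\mathcal{F}_n]\leq W^i_n(s_n).
\end{equation}
Equality holds exactly when $a^i_n$ maximizes $z^i_n(s_n)+\varepsilon^i_n$ with conditional probability one. In particular, $V^i_n\leq W^i_n$.

{\bf Sufficiency.} By (\ref{dom}) and (\ref{one}), the process $\sum_{l<n}\delta^lr^i_l+\delta^nV^i_n(s_n)$ is a supermartingale under every deviation of player $i$. Letting $n\to\infty$, we see that the deviation yields at most $V^i_0(s_0)$. The same argument applies from any starting date.

{\bf Necessity.} Fix $n\geq1$. Let player $i$ choose the first maximizer of $z^i_n(s_n)+\varepsilon^i_n$ at date $n$, and follow $\sigma$ at all other dates. The law of $s_n$ is at least $c\lambda$. So by (\ref{comp}) the gain from this deviation is
\[
G^i_{0,n}[W^i_n](s_0)-G^i_{0,n}[V^i_n](s_0)\geq c\,\delta^n\lambda(W^i_n-V^i_n).
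\]
The gain cannot be positive, and therefore $W^i_n=V^i_n$, $\lambda$-a.e.
\end{proof}

We turn to existence. For $z\in\R^{A_i}$, let $P_i(z)$ be the law of the first maximizer of $z+e$, where $e$ has law $\nu_i$. We say that the shocks are \emph{of logit type} if:

\medskip
$(H3)$ For each $i$ there is $\tau_i>0$ such that every coordinate of $P_i$ is obtained from positive constants and the functions $e^{z(a)/\tau_i}$, $a\in A_i$, by finitely many additions, multiplications and rational powers (negative powers included).
\medskip

Independent Gumbel shocks of scale $\tau_i$ satisfy $(H3)$, since they give
\[
P_i(z)(a)=e^{z(a)/\tau_i}\Big/\sum_{b\in A_i}e^{z(b)/\tau_i}.
\]
Nested logit shocks with rational nesting parameters also satisfy it, and so does the sum of a Gumbel vector and an independent vector with finitely many values.

\begin{theorem}\label{exist}
Under $(H1)$--$(H3)$, the game has a Markov perfect equilibrium in pure stationary strategies.
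\end{theorem}

Let $d=\sum_i|A_i|$ and write $z=(z^1,\dots,z^N)\in\R^d$. For $g\in(\R^A)^N$ we define
\[
\Psi_g(z)^i=g_i\big(\cdot,(P_j(z^j))_{j\neq i}\big),\qquad \Lambda(g)=\{z\in\R^d:\ z=\Psi_g(z)\}.
\]
The set $\Lambda(g)$ parametrizes the equilibria of the one-step game $g$ with shocks. Note that $|\Psi_g(z)|_\infty\leq|g|_\infty$. We first deduce the theorem from the next proposition, and prove the proposition afterwards.

\begin{proposition}\label{stable}
Under $(H3)$, there are nonempty finite sets $\Lambda^*(g)\subset\Lambda(g)$ such that $g\mapsto\Lambda^*(g)$ is lower semicontinuous on $(\R^A)^N$.
\end{proposition}

\noindent{\bf Proof of Theorem \ref{exist}:}
Let $S^a$ be the countable set of atoms of $\lambda$, and $S^c=S\setminus S^a$. Let $\mathcal{B}$ be the set of all $V\in L^\infty(\lambda;\R^N)$ with $|V^i|\leq R$ for each $i$. In the weak$^*$ topology it is compact, convex and metrizable. Since $p(s,a,\cdot)\in L^1(\lambda)$,
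\begin{equation}\label{weak}
V_k\to V\text{ in }\mathcal{B}\quad\Longrightarrow\quad g(s,V_k)\to g(s,V)\text{ for every }s\in S.
\end{equation}
Moreover, $|g(s,V)|_\infty\leq R':=C+\delta R$ on $\mathcal{B}$, and $R'+C=R$. By Lemma \ref{castaing} and the finiteness of $\Lambda^*(g)$, there are Borel maps $\xi_l$ with $\Lambda^*(g)=\{\xi_l(g):l\geq1\}$.

\medskip
{\bf Step 1}: \emph{Pasting on the atomless part.} This step is omitted if $\lambda(S^c)=0$. For $V\in\mathcal{B}$, put
\[
F(V)=\big\{z\in L^1(S^c,\lambda;\R^d):\ z(s)\in\Lambda^*(g(s,V))\ \text{a.e.}\big\}.
\]
This set contains $\xi_1(g(\cdot,V))$ and is decomposable. It is closed, because a sequence converging in $L^1$ has a subsequence converging a.e.

Let $V_k\to V$ and $z\in F(V)$. Let $O_{k,l}$ be the set of those $s\in S^c$ for which $l$ is the first index minimizing $|\xi_l(g(s,V_k))-z(s)|$. For each $k$ these sets form a Borel partition of $S^c$, and
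\[
z_k=\sum_{l\geq1}1_{O_{k,l}}\,\xi_l(g(\cdot,V_k))\in F(V_k).
\]
By (\ref{weak}) and Proposition \ref{stable}, $z_k\to z$ a.e. As $|z_k|_\infty\leq R'$, the convergence also holds in $L^1$. Thus $F$ is lower semicontinuous, and Lemma \ref{selection} gives a continuous map $\zeta:\mathcal{B}\to L^1(S^c,\lambda;\R^d)$ with $\zeta(V)\in F(V)$.

\medskip
{\bf Step 2}: \emph{A fixed point.} Let $\mathcal{Z}=([-R',R']^d)^{S^a}$, with the product topology. For $(V,z)\in\mathcal{B}\times\mathcal{Z}$, define
\[
\widehat z(s)=\begin{cases}\Psi_{g(s,V)}(z(s)),&s\in S^a,\\ \zeta(V)(s),&s\in S^c,\end{cases}
\qquad \widehat V^i(s)=h_i(\widehat z^{\,i}(s)).
\]
Then $(\widehat V,\widehat z|_{S^a})\in\mathcal{B}\times\mathcal{Z}$. Along a convergent sequence in $\mathcal{B}\times\mathcal{Z}$, the functions $\widehat z$ converge pointwise on $S^a$ by (\ref{weak}), and in $L^1$ on $S^c$ by Step 1. Hence the functions $\widehat V$ converge in $L^1(\lambda)$. Being uniformly bounded, they converge weak$^*$. The map $(V,z)\mapsto(\widehat V,\widehat z|_{S^a})$ is therefore continuous, and it has a fixed point by the Schauder--Tychonoff theorem. This gives bounded Borel functions $V$ and $z$ on $S$ such that
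\begin{equation}\label{fixed}
z(s)\in\Lambda(g(s,V)),\qquad V^i(s)=h_i(z^i(s)),\quad i=1,\dots,N,
\end{equation}
outside a Borel $\lambda$-null set. On that set we redefine $z(s)=\xi_1(g(s,V))$ and $V^i(s)=h_i(z^i(s))$. By $(H2)$ this does not change $g(\cdot,V)$, so (\ref{fixed}) now holds everywhere.

\medskip
{\bf Step 3}: \emph{Verification.} Let player $i$ always choose the first maximizer of $z^i(s_n)+\varepsilon^i_n$. In state $s$ this action has law $P_i(z^i(s))$. By (\ref{fixed}), $V^i=G^i_{n,n+1}[V^i]$, so $V_n=V$ for all $n$. Consequently $z^i_n=z^i$ and $W^i_n=V^i$, and Theorem \ref{char}(i) applies.\hfill$\Box$

\medskip
Proposition \ref{stable} rests on the following lemma. For Gumbel shocks, $\Lambda(g)$ corresponds to the logit equilibria of McKelvey and Palfrey \cite{MK}, whose generic finiteness is classical. Generic finiteness would not suffice here, because the games $g(s,V)$ depend on the unknown $V$.

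\begin{lemma}\label{finite}
Under $(H3)$, the set $\Lambda(g)$ is finite for every $g\in(\R^A)^N$.
\end{lemma}

\begin{proof}
All intermediate expressions in $(H3)$ are positive, so $\Psi_g$ is real-analytic. The set $\Lambda(g)$ is compact. If it is infinite, then by Lemma \ref{curve} it contains a nonconstant analytic arc $t\mapsto z(t)$.

Among the $d$ functions $y_{i,a}(t)=z^i(t)(a)/\tau_i$, choose a maximal family $y_1,\dots,y_r$ which is linearly independent over $\mathbb{Q}$ modulo constants. Since the arc is nonconstant, $r\geq1$. Put $\mathbb{K}=\mathbb{C}(e^{y_1},\dots,e^{y_r})$.

Each $y_{i,a}$ is a constant plus a rational combination of $y_1,\dots,y_r$, so each $e^{y_{i,a}}$ is algebraic over $\mathbb{K}$. By $(H3)$, the coordinates of $P_i(z^i(t))$ are algebraic over $\mathbb{K}$. The equation $z=\Psi_g(z)$ expresses each $y_{i,a}$ as a polynomial in these coordinates. Hence $y_1,\dots,y_r$ are algebraic over $\mathbb{K}$. The field $\mathbb{K}(y_1,\dots,y_r)$ thus has transcendence degree at most $r$ over $\mathbb{C}$, which contradicts Lemma \ref{ax}.
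\end{proof}

\noindent{\bf Proof of Proposition \ref{stable}:}
We use the classical fact that a fixed point of nonzero index persists under perturbation. By Lemma \ref{finite}, each $z\in\Lambda(g)$ is an isolated zero of $\mathrm{id}-\Psi_g$. Its index is the Brouwer degree of this map on a small ball around $z$. Let $\Lambda^*(g)$ be the set of zeros with nonzero index. As $\Psi_g$ is bounded, the degree on a large ball is $1$. So the indices add up to $1$, and $\Lambda^*(g)\neq\emptyset$.

Let $z\in\Lambda^*(g)$, and let $U$ be an arbitrarily small open ball around $z$ whose closure contains no other point of $\Lambda(g)$. If $g_k\to g$, then $\Psi_{g_k}\to\Psi_g$ uniformly. For large $k$, the degree of $\mathrm{id}-\Psi_{g_k}$ on $U$ is therefore defined and nonzero. By Lemma \ref{finite}, it is the sum of the indices of the finitely many points of $\Lambda(g_k)\cap U$. Hence $\Lambda^*(g_k)\cap U\neq\emptyset$.\hfill$\Box$

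\begin{remark}
Hypothesis $(H3)$ was used only to ensure that the $P_i$ are continuous and that every $\Lambda(g)$ is finite. Both properties also hold if $N=2$, $|A_1|=2$ and the $P_i$ are analytic and strictly positive, as for independent Gaussian shocks. Indeed, a point of $\Lambda(g)$ is then determined by the probability $t$ of the first action of player 1, and $t$ is a fixed point of an analytic map $\R\to(0,1)$. We do not treat Gaussian shocks in larger games.
\end{remark}

We now show that $(H1)$ and $(H2)$ alone give no Markov equilibrium. Let $\T=\R/2\pi\mathbb{Z}$, with normalized Lebesgue measure $m$. Let $S=\T\times\{0,1,2,3,4\}$, and let $\lambda$ be the product of $m$ and the uniform distribution. Fix $\kappa\in\{0,1\}$ and $0<\eta\leq1/100$.

In the game $\Gamma_\kappa$, players 1 and 2 choose $a\in\{-1,1\}$ and $b\in\{-1,1\}$, respectively. Their shocks are $\varepsilon^1(a)=\kappa a\omega_1$ and $\varepsilon^2(b)=\kappa b\omega_2$, with $\omega_1,\omega_2$ uniform on $[-1,1]$. Thus $\Gamma_0$ has no shocks. The stage payoffs in state $(x,j)$ are
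\[
\begin{array}{c|ccccc}
j&0&1&2&3&4\\ \hline
u_1&\kappa ab&\kappa ab+2b&ab&ab+1-b&0\\
u_2&ab&ab&\kappa ab&\kappa ab&\frac34-\frac\kappa2
\end{array}
\]
Put $\chi_{jj'}(l)=5(1_{\{l=j\}}-1_{\{l=j'\}})$ and
\[
k(x,y)=\sinh(\cos(3x-y))+\cos x\,\cosh(\cos(3x-y)).
\]
The density of the transition from $(x,j)$ to $(y,l)$ is
\[
p=\begin{cases}
1+\eta a\big(k(x,y)\chi_{10}(l)+\chi_{32}(l)\sin x\big),&j=0,1,\\
1+\eta b\,\chi_{14}(l),&j=2,3,\\
1,&j=4.
\end{cases}
\]
Each $\chi_{jj'}$ has mean zero, and $|k|\leq e<3$. So $p$ is a probability density, analytic in $(x,y)$, with $|p-1|\leq15\eta$.

\begin{theorem}\label{nonexist}
For every $\delta\in(0,1)$ and every initial state, neither $\Gamma_0$ nor $\Gamma_1$ has a Nash equilibrium in Markov strategies, pure or mixed.
\end{theorem}

\begin{remark}
The numbers of players and of actions are the smallest possible, since a game in which only one player has a choice is a Markov decision problem. The initial state is arbitrary, so allowing strategies to depend on it does not help. In particular, the dependence on the previous state in \cite{JN} cannot be replaced by a dependence on the date and the initial state.
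\end{remark}

Two lemmas precede the proof. For $f\in L^\infty(m)$, let $Kf(x)=\int k(x,y)f(y)\,m(dy)$. For integers $r\geq0$, let
\[
\mathcal{C}_r=\{f\in L^\infty(m):\ f(\cdot+\pi/3^r)=-f\ \text{a.e.}\}.
\]

\begin{lemma}\label{kernel}
Let $f\in L^\infty(m)$ and $c\in\R$.

(i) The function $Kf+c\sin$ has finitely many zeros, unless $f=0$ a.e. and $c=0$.

(ii) $Kf\in\mathcal{C}_0$. If $f\in\mathcal{C}_r$, then $Kf\in\mathcal{C}_{r+1}$.

(iii) If $f\in\mathcal{C}_r$ for all $r$, then $f=0$ a.e.
\end{lemma}

\begin{proof}
Let $F_o$ and $F_e$ be the convolutions of $f$ with $\sinh\circ\cos$ and with $\cosh\circ\cos$. They are real-analytic, $F_o(\cdot+\pi)=-F_o$, $F_e(\cdot+\pi)=F_e$, and
\begin{equation}\label{K}
Kf(x)=F_o(3x)+F_e(3x)\cos x.
\end{equation}

(i) If the analytic function $Kf+c\sin$ has infinitely many zeros on $\T$, it vanishes identically. Evaluating it at $x_l=x+2\pi l/3$ gives
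\[
F_o(3x)+F_e(3x)\cos x_l+c\sin x_l=0,\qquad l=0,1,2.
\]
The three points $(\cos x_l,\sin x_l)$ are not collinear, so $F_o(3x)=F_e(3x)=c=0$. Hence $F_o+F_e$, the convolution of $f$ with $e^{\cos}$, vanishes. All Fourier coefficients of $e^{\cos t}=\sum_n(e^{it}+e^{-it})^n/(2^nn!)$ are strictly positive. Therefore $f=0$ a.e.

(ii) The first assertion follows from (\ref{K}). Let $f\in\mathcal{C}_r$. As $3^r$ is odd, $f(\cdot+\pi)=-f$. Then $F_e=F_e(\cdot+\pi)=-F_e$, so $F_e=0$, and
\[
Kf(x+\pi/3^{r+1})=F_o(3x+\pi/3^r)=-F_o(3x)=-Kf(x).
\]

(iii) The Fourier coefficients of $f$ satisfy $(e^{il\pi/3^r}+1)\widehat f(l)=0$ for all $l$ and $r$. For fixed $l$, the first factor tends to $2$ as $r\to\infty$.
\end{proof}

Put $H(t)=\E|t+\kappa\omega_1|$. For $|t|\leq1$ we have $H(t)=|t|$ if $\kappa=0$, and $H(t)=(1+t^2)/2$ if $\kappa=1$. We call $y\in[-1,1]$ a \emph{response} to $t\in\R$ if
\[
ty=|t|\quad(\kappa=0),\qquad\qquad y=\max(-1,\min(1,t))\quad(\kappa=1).
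\]
Suppose that a player faces $z(a)=ta+w$ and maximizes $z+\varepsilon$. Then the mean action is a response to $t$, and the expected payoff is $H(t)+w$.

\begin{lemma}\label{switch}
Let $y$ be a response to $\kappa y'+t$, and let $y'$ be a response to $y$.

(i) If $t\neq0$, then $y=y'=\sgn t$.

(ii) If $|y'|\leq1/4$, then $H(y)\leq17/32$.
\end{lemma}

\begin{proof}
For $\kappa=0$ we have $ty=|t|$ and $yy'=|y|$. This gives (i), and shows that $y=0$ when $|y'|<1$. For $\kappa=1$ we have $y'=y$ and $y=\max(-1,\min(1,y+t))$. The latter equation forces $y=\sgn t$ when $t\neq0$. Finally, $H(y)=(1+y^2)/2\leq17/32$ when $|y|\leq1/4$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{nonexist}:}
For a bounded Borel function $v$ on $S$, put
\[
Lv=K\big(v(\cdot,1)-v(\cdot,0)\big)+m\big(v(\cdot,3)-v(\cdot,2)\big)\sin,\qquad
\ell(v)=m\big(v(\cdot,1)-v(\cdot,4)\big).
\]
Then $|Lv|\leq4\osc v$, $|\ell(v)|\leq\osc v$, and
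\begin{equation}\label{trans}
\int v\,dq(\cdot|(x,j),a,b)=\lambda(v)+\eta a\,Lv(x)1_{\{j=0,1\}}+\eta b\,\ell(v)1_{\{j=2,3\}}.
\end{equation}
Suppose that a Markov profile is a Nash equilibrium for some initial state. Let $V^i_n$ be its continuation payoffs, and let $\bar a_n(x,j)$ and $\bar b_n(x,j)$ be its mean actions.

\medskip
{\bf Step 1}: \emph{A bound.} Let $M=\sup_n\osc V^2_n<\infty$. Since $|r^2_n|\leq2$, (\ref{trans}) gives $|V^2_n-\delta\lambda(V^2_{n+1})|\leq2+4\eta M$. Hence $M\leq4+8\eta M$, so $M\leq5$ and
\begin{equation}\label{small}
\delta\eta|LV^2_{n+1}|\leq20\eta\leq1/5.
\end{equation}

{\bf Step 2}: \emph{The one-step relations.} Define
\[
f_n=V^1_n(\cdot,1)-V^1_n(\cdot,0),\quad c_n=m\big(V^1_n(\cdot,3)-V^1_n(\cdot,2)\big),\quad d_n=V^2_n(\cdot,1)-V^2_n(\cdot,4),
\]
and
\begin{equation}\label{signals}
\alpha_n=\delta\eta LV^1_{n+1}=\delta\eta(Kf_{n+1}+c_{n+1}\sin),\qquad
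\beta_n=\delta\eta\,\ell(V^2_{n+1})=\delta\eta\,m(d_{n+1}).
\end{equation}
By Theorem \ref{char}(ii), for a.e. $x$ the relation (\ref{dom}) holds at $(x,j)$ for all $j$ and all $n\geq1$. Fix such an $x$, and let $n\geq1$. We omit the argument $(x,j)$ of the mean actions. By (\ref{trans}) and the equality case of (\ref{one}):
\begin{itemize}
\item for $j=0,1$, $\bar a_n$ is a response to $\kappa\bar b_n+\alpha_n(x)$, and $\bar b_n$ is a response to $\bar a_n$;
\item for $j=2,3$, $\bar b_n$ is a response to $\kappa\bar a_n+\beta_n$, and $\bar a_n$ is a response to $\bar b_n$.
\end{itemize}
With $w^i_n=\delta\lambda(V^i_{n+1})$, and since $H(0)=\kappa/2$, the payoffs are
\begin{align*}
V^1_n(x,j)&=w^1_n+H(\kappa\bar b_n+\alpha_n(x))+2\bar b_n1_{\{j=1\}},&&j=0,1,\\
V^1_n(x,j)&=w^1_n+H(\bar b_n)+\delta\eta\bar b_n\ell(V^1_{n+1})+(1-\bar b_n)1_{\{j=3\}},&&j=2,3,\\
V^2_n(x,1)&=w^2_n+H(\bar a_n)+\delta\eta\bar a_nLV^2_{n+1}(x),\\
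V^2_n(x,4)&=w^2_n+3/4.
\end{align*}
We draw three consequences.

(a) \emph{If $\alpha_n(x)\neq0$, then $f_n(x)=2\sgn\alpha_n(x)$ and $d_n(x)>0$.} By Lemma \ref{switch}(i), both mean actions equal $\sgn\alpha_n(x)$ at $(x,0)$ and at $(x,1)$. This gives the value of $f_n(x)$. By (\ref{small}), $d_n(x)\geq1-\frac34-\frac15>0$.

(b) \emph{If $f_n(x)=0$, then $\alpha_n(x)=0$ and $d_n(x)<0$.} The first assertion follows from (a). It implies
\[
2|\bar b_n(x,1)|=|H(\kappa\bar b_n(x,1))-H(\kappa\bar b_n(x,0))|\leq1/2.
\]
Lemma \ref{switch}(ii) and (\ref{small}) then give $d_n(x)\leq\frac{17}{32}-\frac34+\frac15<0$.

(c) \emph{If $\beta_n\neq0$, then $c_n=1-\sgn\beta_n$.} Indeed, Lemma \ref{switch}(i) gives $\bar b_n(x,2)=\bar b_n(x,3)=\sgn\beta_n$ for a.e. $x$.

\medskip
{\bf Step 3}: \emph{For every $n\geq1$, $\alpha_n\neq0$ a.e.} Suppose that this fails for some $n$. By (\ref{signals}) and Lemma \ref{kernel}(i), $f_{n+1}=0$ a.e. and $c_{n+1}=0$. By (b), $\alpha_{n+1}=0$ a.e., and Lemma \ref{kernel}(i) now gives $f_{n+2}=0$ a.e. Using (b) again, we get $d_{n+2}<0$ a.e., so $\beta_{n+1}<0$. By (c), $c_{n+1}=2$, a contradiction.

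\medskip
{\bf Step 4}: \emph{Conclusion.} By Step 3 and (a), $|f_n|=2$ and $d_n>0$ a.e. for all $n\geq1$. Hence $\beta_n>0$, and $c_n=0$ by (c). So (a) and (\ref{signals}) yield
\[
f_n=2\sgn(Kf_{n+1})\quad\text{a.e.},\qquad n\geq1.
\]
The function $\sgn$ is odd, so composition with it preserves each $\mathcal{C}_r$. By Lemma \ref{kernel}(ii), all the $f_n$ belong to $\mathcal{C}_0$, and if they all belong to $\mathcal{C}_r$, then they all belong to $\mathcal{C}_{r+1}$. Lemma \ref{kernel}(iii) gives $f_1=0$ a.e., which contradicts $|f_1|=2$.\hfill$\Box$

\medskip
Finally, we check that a punishment lasting one period removes the obstruction in $\Gamma_0$.

\begin{proposition}
For every $\delta\in(0,1)$, the game $\Gamma_0$ has a pure subgame perfect equilibrium whose actions depend only on the current state and on one bit of memory.
\end{proposition}

\begin{proof}
The bit $\theta\in\{-1,1\}$ starts at $1$. In state $(x,j)$ both players choose $\theta$ if $j\leq1$, and $1$ otherwise. The next bit is $-1$ if $j\leq1$ and $a\neq\theta$, and is $1$ in all other cases. We adjoin the bit to the state. By Theorem \ref{char}(i), it suffices to exclude profitable one-step deviations. Let $V^{i,\theta}$ denote the continuation payoffs.

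By (\ref{trans}), $V^{1,\theta}(\cdot,1)-V^{1,\theta}(\cdot,0)=2\theta$ and $V^{1,\theta}(\cdot,3)=V^{1,\theta}(\cdot,2)$, so $|LV^{1,\theta}|\leq6$. By Lemma \ref{kernel}(ii), $m(Lv)=0$ for every $v$. Hence
\[
\lambda(V^{1,1})-\lambda(V^{1,-1})=4/5,\qquad \ell(V^{2,1})=1/4.
\]
For $j\leq1$, a deviation of player 1 leaves that player's stage payoff unchanged and changes the discounted continuation payoff by at most $\delta(-\frac45+12\eta)<0$. For $j=2,3$, player 2 has stage payoff $0$ and prefers $b=1$, because $\ell(V^{2,1})>0$. In every other case the player's action affects neither the next state nor the next bit, and the prescribed action maximizes the stage payoff.
\end{proof}

\end{document}
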